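\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\Exp}{Exp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\bn}{\mathbf n}
\newcommand{\bk}{\mathbf k}
\newcommand{\bmu}{\boldsymbol\mu}

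\title{On the Braiding of $W_N$ Conformal Blocks\\ and S-Duality of Nekrasov Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the connection problem between $x=0$ and $x=\infty$ for the 4d Nekrasov function of the $U(N)$ theory with $2N$ flavours, for every $N\ge2$, every $b>0$ and imaginary masses. This function is the four-point $W_N$ conformal block with two semi-degenerate fields. The braiding kernel is an $(N-1)$-fold hyperbolic hypergeometric integral of the form proposed by Le Floch. It follows that the four-sphere partition function of $SU(N)$ superconformal QCD is invariant under S-duality, or equivalently that the corresponding Toda four-point function is crossing symmetric under $x\to1/x$. The proof takes the limit $q\to1$ in an integral equation for $q$-conformal blocks.
\end{abstract}

\section{Introduction}

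Conformal blocks enter the theory of isomonodromic deformations through their monodromy. The series of Gamayun, Iorgov and Lisovyy for the tau function of the sixth Painlev\'e equation~\cite{GIL} was derived in~\cite{ILT} from the braiding of a degenerate Virasoro field with a generic one. The same mechanism works for the $W_N$-algebra with $c=N-1$~\cite{GIL2}. It also works for $q$-difference systems, with 5d Nekrasov functions in place of conformal blocks~\cite{JNS,Nagoya}. In all these papers one of the two braided fields is degenerate, and the braiding matrix is the connection matrix of an ordinary or basic hypergeometric series.

If neither field is degenerate, the braiding matrix becomes an integral operator. For the Virasoro algebra its kernel was found by Ponsot and Teschner~\cite{PT}, and crossing symmetry of Liouville correlators was proved by probabilistic methods in~\cite{GKRV}. For $N\ge3$, braiding with degenerate fields was studied in~\cite{FL07,GL}. Le Floch~\cite{LF} proposed a kernel for two semi-degenerate fields, given by an $(N-1)$-fold integral of double sine functions; see also~\cite{GMS}.

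By the AGT correspondence~\cite{AGT,Wyl,FL12}, these blocks are the Nekrasov functions~\cite{Nek} of the $U(N)$ theory with $2N$ flavours. Their braiding expresses the S-duality of superconformal QCD~\cite{APS}, which predicts that the partition function on the four-sphere~\cite{Pestun,HH} is invariant when the instanton parameter $x$ is inverted. For $N\ge3$ we know of no proof of the braiding formula or of this invariance. The analytic results known to us~\cite{FM,LF26} concern convergence of instanton sums, and do not continue them across the circle $|x|=1$.

In this paper we prove both statements for all $N\ge2$ and $b>0$ (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}). The blocks continue analytically to the cut plane $\C\setminus[0,\infty)$, and their expansions at $0$ and at $\infty$ are related by an explicit operator independent of $x$.

We start from a $q$-deformed statement. Gaiotto and Kim~\cite{GK} conjectured that 5d Nekrasov functions satisfy an integral equation whose kernel is the elliptic Fourier transform of~\cite{SW}. We need this equation as a tool and include a proof. It produces one function of $x$ with two integral representations, valid inside and outside the unit circle. The main difficulty is the limit $q\to1$, since the Coulomb parameters then range over a torus of diverging size. We control it through a positivity property of instanton sums, which comes from the orthogonal basis of the shuffle algebra. The resulting bounds degenerate at $|x|=1$, but slowly enough for Levinson's log-log theorem to join the two limits.

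Section~\ref{S2} defines the conformal blocks and the braiding operator, and states the main theorem. Section~\ref{S3} treats the connection problem for $q$-conformal blocks. Section~\ref{S4} contains the estimates and the passage to the limit.

\medskip\noindent
{\bf Notation.} We fix $b>0$ and put $Q=b+b^{-1}$. Let $\Gamma_b$ be the double gamma function with periods $b$, $b^{-1}$, and let $S_b(\xi)=\Gamma_b(\xi)/\Gamma_b(Q-\xi)$. Then
\[
S_b(\xi)S_b(Q-\xi)=1,\qquad S_b(\xi+b)=2\sin(\pi b\xi)S_b(\xi),\qquad \lim_{\xi\to0}2\pi\xi S_b(\xi)=1 .
\]
The origin is the only pole of $S_b$ with $\Re\xi>-\min(b,b^{-1})$. The functions
\begin{equation}\label{eq:Phi}
\Phi_\pm(\xi)=\exp\Bigl(\pm\tfrac{\pi\ii}2\bigl((\xi-Q/2)^2-\tfrac{b^2+b^{-2}}{12}\bigr)\Bigr)S_b(\xi)
\end{equation}
tend to $1$ exponentially fast as $\Im\xi\to\pm\infty$ in vertical strips.

We use plethystic notation. An alphabet $A$ has power sums $A_l$ ($l\ge1$), and $\Exp[A]=\exp\sum_lA_l/l$. Every variable counts as a letter, so that $\Exp[\xi]=(1-\xi)^{-1}$. The alphabet $A^*$ has the inverse letters, and $\bar A$ has the complex conjugate power sums. For a tuple $y$ we write $Y=\sum y_c$ and $\det y=\prod y_c$, and similarly for other tuples. We set
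\[
M=(1-p)(1-q),\qquad \Gamma(\xi)=\Exp\Bigl[\frac{\xi-pq/\xi}{M}\Bigr],\qquad \Gamma(Z/Y)=\prod_{c,d}\Gamma(z_c/y_d).
\]
Thus $\Gamma$ is the elliptic gamma function. We abbreviate $(\xi;q)_\infty$ to $(\xi;q)$. For a box $\square=(i,k)$ and a partition $\mu$, put $\mathrm{arm}_\mu(\square)=\mu_i-k$ and $\mathrm{leg}_\mu(\square)=\mu'_k-i$.

\section{Conformal blocks}\label{S2}

\subsection{Definitions}

Let $N\ge2$ and $\mathfrak a=\{a\in(\ii\R)^N\mid\sum a_c=0\}$. We fix masses $m\in(\ii\R)^{2N}$ and put
\[
m_0=\frac1{2N}\sum_{j=1}^{2N}m_j,\qquad m_j^\vee=2m_0-m_j,\qquad
\Delta_m=\frac{NQ^2}4+2Nm_0^2-\frac12\sum_{j=1}^{2N}m_j^2\in\R .
\]
The involution $m\mapsto m^\vee$ preserves $m_0$, $\sum m_j^2$ and $\Delta_m$.

\begin{Definition}
The Nekrasov function is the sum over $N$-tuples of partitions
\[
\cZ(a,m;x)=\sum_{\bmu}\bigl((-1)^Nx\bigr)^{|\bmu|}\prod_{c=1}^N\prod_{\square=(i,k)\in\mu^{(c)}}
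\frac{\prod_{j=1}^{2N}\bigl(\frac Q2+m_j+a_c+(i-1)b+(k-1)b^{-1}\bigr)}{\prod_{d=1}^N\epsilon_{cd}(\square)\bigl(Q-\epsilon_{cd}(\square)\bigr)},
\]
where $\epsilon_{cd}(\square)=a_d-a_c+b(\mathrm{leg}_{\mu^{(d)}}(\square)+1)-b^{-1}\mathrm{arm}_{\mu^{(c)}}(\square)$. The conformal block is
\begin{gather*}
\F(a,m;x)=(-x)^{-(\sum a_c^2+\Delta_m)/2}(1-x)^{-NQm_0}\,\cP(a,m)\,\cZ(a,m;x),\\
\cP(a,m)=\frac{\prod_{j,c}\Gamma_b(Q/2+m_j+a_c)}{\prod_{c\ne d}\Gamma_b(Q+a_c-a_d)} .
\end{gather*}
\end{Definition}

We shall see in Proposition~\ref{prop:est} that the coefficients of $\cZ$ are regular near $\mathfrak a$ for every $b>0$, and that the series converges for $|x|<1$. Up to powers of $x$ and $1-x$, $\cZ$ is the four-point $W_N$ block of central charge $(N-1)(1+N(N+1)Q^2)$ with semi-degenerate fields at $x$ and $1$~\cite{Wyl,FL12}. The proofs below do not use this identification.

\subsection{An integral transform}

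On $\mathfrak a$ and on $(\ii\R)^{N-1}$ we have the positive measures
\[
d\varpi(a)=\frac1{N!}\frac{\prod_{c<N}d\Im a_c}{\prod_{c\ne d}S_b(a_c-a_d)},\qquad
d\varpi'(\gamma)=\frac1{(N-1)!}\frac{\prod_{i<N}d\Im\gamma_i}{\prod_{i\ne k}S_b(\gamma_i-\gamma_k)} .
\]
Let $\mathcal H$ and $\mathcal H'$ be the corresponding $L^2$ spaces of symmetric functions. Call a symmetric function $f$ \emph{admissible} if it is holomorphic, with Gaussian decay, in a tube around $\mathfrak a$ inside the hyperplane $\sum a_c=0$. Admissible functions are dense in $\mathcal H$. For such $f$ and $\Re\gamma_i>0$, set
\begin{equation}\label{eq:U}
(\U f)(\gamma)=\int_{\mathfrak a}\prod_{i=1}^{N-1}\prod_{c=1}^NS_b(\gamma_i-a_c)\,f(a)\,d\varpi(a).
\end{equation}

To continue this to $\Re\gamma_i=0$ we use the Cauchy determinant in the form
\begin{equation}\label{eq:rho}
\sum_{\pi\in\mathfrak S_N}\rho(z,\pi y)=1,\qquad
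\rho(z,y)=\frac{\prod_{c\ne d}(y_d-z_c)}{\prod_{c<d}(z_c-z_d)(y_d-y_c)} .
\end{equation}
We may therefore insert $N!\,\rho((\gamma,\infty),a)$ into~\eqref{eq:U}. Its denominator in $a$ is cancelled by zeros of $d\varpi$, and its numerator cancels the poles $a_c=\gamma_i$ with $c\neq i$. We can then move the contour to
\begin{equation}\label{eq:contour}
\Re a_i=-\eta\quad(i<N),\qquad \Re a_N=(N-1)\eta
\end{equation}
for small $\eta>0$. This defines $\U f$ on $(\ii\R)^{N-1}$.

The transform $\U$ is the recursion step for the wave functions of the $q$-Toda chain~\cite{KLS}, and the next statement is closely related to their Plancherel formula~\cite{SS}.

\begin{Proposition}\label{prop:iso}
The map $\U$ extends to an isometry $\mathcal H\to\mathcal H'$.
\end{Proposition}

\begin{proof}
Let $f$ be admissible. By~\eqref{eq:Phi}, $|\U f(\gamma+\varepsilon)|^2d\varpi'(\gamma)$ decays exponentially, uniformly for small $\varepsilon\ge0$ added to all coordinates. Hence $\|\U f\|^2=\lim_{\varepsilon\to0+}\|\U f(\cdot+\varepsilon)\|^2$.

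We use the following case of~\cite[Theorem 5.5.11]{Bult}. If $0<\Re\alpha_c,\Re\alpha'_c<Q/2$, and $\Sigma=\sum_{c=1}^N(\alpha_c+\alpha'_c)$ satisfies $\Re\Sigma<2Q$, then
\begin{multline*}
\int\prod_{i,c}S_b(\alpha_c+\gamma_i)S_b(\alpha'_c-\gamma_i)\,d\varpi'(\gamma)\\
=S_b\bigl(Q-\tfrac\Sigma2\bigr)^2\prod_{c,d}S_b(\alpha_c+\alpha'_d)\int_{\ii\R}\prod_cS_b\bigl(\tfrac Q2-\alpha_c+\tau\bigr)S_b\bigl(\tfrac Q2-\alpha'_c-\tau\bigr)\,d\Im\tau .
\end{multline*}
Take $\alpha=\varepsilon-a$ and $\alpha'=\varepsilon+a'$ with $a,a'\in\mathfrak a$, and put $\xi_{cd}=2\varepsilon+a'_d-a_c$. We have $S_b(Q-N\varepsilon)\sim2\pi N\varepsilon$, and the $\tau$-integrand decays like $e^{-2\pi N\varepsilon|\tau|}$. So the right-hand side is $4\pi N\varepsilon\,\Theta_\varepsilon(a,a')\prod_{c,d} S_b(\xi_{cd})$, where $\Theta_\varepsilon=O(e^{C(|a|+|a'|)})$, and $\Theta_\varepsilon\to1$ as $\varepsilon\to0$ and $a'\to a$.

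Integrate against $f(a)\overline{f(a')}\,d\varpi(a)\,d\varpi(a')$ and insert $N!\,\rho(a-\varepsilon,a'+\varepsilon)$. This gives
\[
\|\U f(\cdot+\varepsilon)\|^2=\iint\varphi_\varepsilon(a,a')\,\frac{4\pi N\varepsilon}{\prod_c2\pi\xi_{cc}}\prod_{c<N}d\Im a_c\,d\Im a'_c .
\]
Here $\varphi_\varepsilon$ has a Gaussian bound independent of $\varepsilon$. As $\varepsilon\to0$ and $a'\to a$, it tends to $|f(a)|^2$ times the density of $d\varpi$. The second factor is a rescaling of a fixed integrable function of $a'-a$. Its integral is $1$, because $\int_{\Re\xi=\varepsilon_1}(2\pi\xi)^{-1}(2\pi(\varepsilon_2-\xi))^{-1}d\Im\xi=(2\pi\varepsilon_2)^{-1}$ for $0<\varepsilon_1<\varepsilon_2$. So it is an approximate identity, and the limit is $\|f\|^2$.
\end{proof}

\subsection{Braiding relation}

Put $\gamma_i^\vee=-2m_0-\gamma_i$, and define a unitary operator on $\mathcal H'$ by
\[
(\D g)(\gamma)=\prod_{i=1}^{N-1}\prod_{j=1}^{2N}S_b(Q/2+m_j+\gamma_i)\cdot g(\gamma^\vee).
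\]

\begin{Theorem}\label{thm:main}
Let $N\ge2$, $b>0$ and $m\in(\ii\R)^{2N}$. The function $x\mapsto\F(\cdot,m;x)$, defined for $|x|<1$ and $x\notin[0,1)$, takes values in $\mathcal H$ and extends to a holomorphic function $\C\setminus[0,\infty)\to\mathcal H$. On this domain
\[
\U\F(\cdot,m;x)=\D\,\U\F(\cdot,m^\vee;1/x).
\]
In particular, $\F(\cdot,m;x)=\mathcal B\F(\cdot,m^\vee;1/x)$ with $\mathcal B=\U^*\D\U$.
\end{Theorem}

Written out as a distribution, the kernel of $\mathcal B$ is
\[
\mathcal B(a,a')=\int\prod_{i=1}^{N-1}\Bigl(\prod_{j=1}^{2N}S_b\bigl(\tfrac Q2+m_j+\gamma_i\bigr)\prod_{c=1}^NS_b(a_c-\gamma_i)S_b(-2m_0-a'_c-\gamma_i)\Bigr)d\varpi'(\gamma).
\]
Its $4N$ parameters add up to $NQ$. This is the $U(N-1)$ integral with $2N$ flavours of~\cite{LF,GMS}. For $N=2$ it is an integral of Ponsot--Teschner type.

Let $\Upsilon(\xi)=(\Gamma_b(\xi)\Gamma_b(Q-\xi))^{-1}$. For $0<|x|<1$ define
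\[
\mathcal C(m;x)=\frac1{N!}\int_{\mathfrak a}|x|^{-\sum a_c^2-\Delta_m}\frac{\prod_{c\ne d}\Upsilon(a_c-a_d)}{\prod_{j,c}\Upsilon(\frac Q2+m_j+a_c)}\bigl|(1-x)^{-NQm_0}\cZ(a,m;x)\bigr|^2\prod_{c<N}d\Im a_c .
\]
Up to elementary factors, this is the partition function of superconformal QCD on the squashed four-sphere~\cite{Pestun,HH}. It is also the conformal block expansion of the Toda four-point function with the structure constants of~\cite{FL07}.

\begin{Corollary}\label{cor:main}
The function $\mathcal C(m;x)$ extends to a real-analytic function on $\C\setminus\{0,1\}$, and
\[
\mathcal C(m;x)=\mathcal C(m^\vee;1/x).
\]
\end{Corollary}

\begin{proof}
We have $\mathcal C(m;x)=\|\F(\cdot,m;x)\|^2$, and this is single-valued for $0<|x|<1$ because $\Delta_m$ and $\sum a_c^2$ are real. Apply Theorem~\ref{thm:main}, Proposition~\ref{prop:iso} and the unitarity of~$\D$.
\end{proof}

\section{$q$-conformal blocks}\label{S3}

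In Sections~\ref{S31} and~\ref{S32} the number $N\ge1$ is arbitrary.

\subsection{Contour integrals}\label{S31}

Let $\kappa=M$ with $|p|,|q|<1$, or $\kappa=(1-t)/(1-p)$ with $|p|,|t|<1$. Put
\[
I^\kappa_k[f]=\frac{\Exp[1-\kappa]^k}{k!}\oint_{|\phi_i|=\varrho}f(\phi_1,\dots,\phi_k)\prod_{i\ne j}\Exp[-\kappa\phi_i/\phi_j]\prod_{i=1}^k\frac{d\phi_i}{2\pi\ii\phi_i} .
\]
We write $J_k[g]=I_k^M[\prod_i g(\phi_i)]$ and
\[
K_\lambda(A,B)=\sum_{k\ge0}\lambda^kJ_k\bigl[\Exp[A/\phi+B\phi]\bigr],\qquad E(\lambda)=K_\lambda(0,0).
\]
The next two lemmas are variants of results of Felder and M\"uller-Lennert~\cite{FM}.

\begin{Lemma}\label{lem:conv}
Let $0<q<1$ and $|p|<1$. Let $g$ be holomorphic and non-zero near the contour, and let $G$ be the geometric mean of $|g|$ on it. Then $|J_k[g]|\le CG^k$, with $C$ locally bounded in the parameters.
\end{Lemma}

\begin{proof}
$J_k[g]$ is the Haar average over $U(k)$ of $\exp\bigl(\sum_l(1-M_l)|\mathrm{tr}\,U^l|^2/l\bigr)\det g(\varrho U)$. The numbers $c_l=\max(0,1-\Re M_l)$ are smaller than $1$ and decay exponentially. Write $\exp(c_l|\mathrm{tr}\,U^l|^2/l)$ as the mean of $\exp(2\sqrt{c_l/l}\Re(\xi_l\,\mathrm{tr}\,U^l))$ over a standard complex Gaussian~$\xi_l$. For real $f$ with Fourier coefficients $f_l$, the Haar average of $\det e^{f(U)}$ is at most $\exp(kf_0+\sum_{l\ge1}l|f_l|^2)$~\cite[Section 5.5]{GS}. The remaining Gaussian integral converges because $c_l<1$.
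\end{proof}

We evaluate $I_k^\kappa$ by decreasing the common radius $\varrho$. Suppose that $f$ is $\prod_i\Exp[A/\phi_i]$ times a symmetric function holomorphic in the polydisc. Since $\Exp[-\kappa\xi]$ is holomorphic near $|\xi|\le1$, we meet only poles of $\Exp[A/\phi]$. Since it vanishes at $\xi=1$, a simple pole $\phi=\xi$ captures only one variable. The other variables are left with an integral of the same kind, in which $A$ is replaced by $A-\kappa\xi$; the extra factor $\Exp[-\kappa\phi/\xi]$ is holomorphic inside the circle. Thus a set of captured points with sum $V$ contributes
\begin{equation}\label{eq:res}
\Exp[(A-\kappa V)V^*]
\end{equation}
times the holomorphic factor. Each letter $1$ removed in taking a residue cancels one removed in $\Exp[1-\kappa]$, so~\eqref{eq:res} needs no regularization.

\begin{Lemma}\label{lem:young}
We have $E(\lambda)=1/\bigl((\lambda;q)(p\lambda;p)\bigr)$. Let $g=\Exp[(Y-S)/\phi]h(\phi)$, where $Y$ and $S$ have $N$ letters, $|y_c|<\varrho$, and $h$ is holomorphic in $|\phi|\le\varrho$. For generic $p$, $q$, $y$,
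\[
\sum_k\lambda^kJ_k[g]=E(\lambda g(0))\sum_{\bmu}\lambda^{|\bmu|}\Exp[(Y-S-MV)V^*]\prod_{\phi\in V}h(\phi),
\]
where $V=\sum_c\sum_{(i,k)\in\mu^{(c)}}y_cp^{i-1}q^{k-1}$.
\end{Lemma}

\begin{proof}
If $V$ comes from a tuple of partitions, the letters of $Y-MV$ with positive coefficient are its addable boxes. So the captured sets are tuples of partitions. Each occurs once, with its boxes listed by decreasing modulus. The $j$ variables which are never captured end up on a small circle. There their weight is holomorphic, with value $g(0)$ at the origin, so by homogeneity they give $g(0)^jJ_j[1]$. This proves the expansion.

Now take $N=1$, $S=qY$ and $h=1$. The left side is $E(\lambda)$ by homogeneity. The right side is $E(q\lambda)\sum_k\lambda^k(pq;p)_k/(p;p)_k=E(q\lambda)(pq\lambda;p)/(\lambda;p)$. This determines $E$.
\end{proof}

\subsection{Macdonald expansion}\label{S32}

From now on $t=1/q$. Let $\sP_\mu$ and $\sQ_\mu$ be the Macdonald functions with parameters $(p,t)$~\cite[Chapter VI]{Mac}. Their coefficients are regular at $p=0$. Write $\sQ_\mu\{B\}=\sQ_\mu[qB/(1-q)]$, so that the Cauchy identity reads $\Exp[-BX/(1-p)]=\sum_\mu\sP_\mu(X)\sQ_\mu\{B\}$. Fix $n\ge0$, and for $\ell(\mu)\le n$ put
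\begin{gather}
e_\mu(\lambda)=\prod_{i=1}^n\frac{(\lambda p^{\mu_i+1}q^i;p)}{(\lambda p^{\mu_i}q^{i-1};p)},\nonumber\\
E_\mu(\lambda)=E(\lambda q^n)e_\mu(\lambda)=E(\lambda)\prod_{(i,k)\in\mu}\frac{1-\lambda p^{k-1}q^{i-1}}{1-\lambda p^kq^i}.\label{eq:Emu}
\end{gather}

Let $|t|<1$, $\kappa=(1-t)/(1-p)$, and let $Z$ and $S$ have $N$ letters. For an entire symmetric function $f$ of $n$ variables and large $\varrho$, set
\[
T[f;Z]=I_n^\kappa\Bigl[f\prod_i\Exp\Bigl[-\frac{t(Z-S)}{(1-p)\phi_i}\Bigr]\Bigr].
\]
For $\bn\in\mathbb Z_{\ge0}^N$ with $|\bn|=n$, let $\mathcal X_\bn$ be the set of alphabets
\[
X=\sum_{c=1}^N\sum_{k=1}^{n_c}s_ct^kp^{\nu_{c,k}},\qquad 0\le\nu_{c,1}\le\dots\le\nu_{c,n_c},
\]
and put $|X|=\sum\nu_{c,k}$. Let $X_\bn$ be the element with $|X|=0$, and let $y_\bn=(s_ct^{n_c})_c$. Then $Y_\bn-S=(1-q)X_\bn$. Finally put
\[
W(X;Z)=\Exp\Bigl[-\frac{((1-t)X+t(Z-S))X^*}{1-p}\Bigr].
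\]

\begin{Lemma}\label{lem:T}
Let $p$, $t$, $s$ be generic, with $|t|<1$ and $p$ small, and let $\ell(\mu)\le n$.
\begin{itemize}
\item[$(1)$] $T[\sP_\mu;Z]=e_\mu(t^n)\,\sP_\mu[(Z-S)/(1-q)]$.
\item[$(2)$] If $\det z/\det s$ is small, or if $f$ is divisible by a high power of $\phi_1\cdots\phi_n$, then $T[f;Z]=\sum_{\bn}\sum_{X\in\mathcal X_\bn}W(X;Z)f(X)$.
\item[$(3)$] We have $|W(X;Y_\bn)|\le C^{1+|X|}$ on $\mathcal X_\bn$, uniformly in $p$. For small $\chi$,
\[
\sum_{X\in\mathcal X_\bn}\chi^{|X|}W(X;Y_\bn)\sP_\mu(X)=e_\mu(\chi t^n)\sP_\mu(X_\bn).
\]
\end{itemize}
\end{Lemma}

\begin{proof}
(1) Expand the weight by the Cauchy identity. Macdonald's orthogonality and norm formula~\cite[VI.9]{Mac} say that $I_n^\kappa[\sP_\mu(\phi)\sQ_{\nu}(\phi^{-1})]=\delta_{\mu\nu}e_\mu(t^n)$.

(2) We apply~\eqref{eq:res}. Suppose that $\phi_{c,1},\dots,\phi_{c,k}$ have been captured in the $c$-th family, and put $\phi_{c,0}=s_c$. The poles of this family still inside the circle are $t\phi_{c,k}p^\nu$, $\nu\ge0$. Hence each $X$ occurs exactly once. Let the variables have moduli comparable to $|p|^{\nu_1},\dots,|p|^{\nu_n}$, and let each be either captured or on a circle avoiding the poles. Then the integrand without $f$ is $O\bigl(\prod_i(|\det z/\det s|\,|t|^{-n})^{\nu_i}\bigr)$. Under either hypothesis the series converges absolutely, and the remainders tend to zero.

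(3) The weight $W(X;Y_\bn)=\Exp[(1-t)(X_\bn-X)X^*/(1-p)]$ is a product of $n|X|$ ratios $(1-t\xi)/(1-\xi)$. At most $n^2$ of the $\xi$ are independent of $p$, and after cancellation they contribute one of finitely many constants. The other ratios are uniformly bounded for small $p$.

Now apply (1) and (2) with $Z=Y_\bn$ to $f=(\phi_1\cdots\phi_n)^\alpha\sP_\mu=\sP_{\mu+\alpha^n}$, with $\alpha$ a large integer. The factor $(ts_ct^{n_c}/\phi;p)$ kills every family with more than $n_c$ points, so only $\mathcal X_\bn$ contributes. Since $e_{\mu+\alpha^n}(t^n)=e_\mu(p^\alpha t^n)$, we get the identity for $\chi=p^\alpha$. These points accumulate at $0$.
\end{proof}

The next formula is a form of the diagonalization in~\cite{FHHSY}.

\begin{Proposition}\label{prop:mac}
As formal power series,
\[
\mathcal J_\lambda(A,B):=\Exp[-AB/M]K_\lambda(A,B)=\sum_\mu E_\mu(\lambda)\,\sP_\mu[A/(1-q)]\,\sQ_\mu\{B\}.
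\]
\end{Proposition}

\begin{proof}
It suffices to take $A=(1-q)X$, where $X$ has $n$ generic letters $x_i$ and $n$ is arbitrary. In Lemma~\ref{lem:young} only $V=(X-X')/(1-p)$ with $X'=\sum x_ip^{\nu_i}$ survives. Hence
\[
\mathcal J_\lambda(A,B)=E(\lambda q^n)\sum_\nu\lambda^{|\nu|}\Exp[(1-q)X'V^*]\Exp[-BX'/(1-p)] .
\]
Consider Lemma~\ref{lem:T}(3) with $N=n$, $\bn=(1,\dots,1)$ and $X_\bn=X$. Its weight is $\Exp[(1-t)VX'^*]=t^{n|\nu|}\Exp[(1-q)X'V^*]$. Each coefficient of $\chi$ there is a rational identity, so it also holds for $|q|<1$. With $\lambda=\chi t^n$, the claim follows from the Cauchy identity.
\end{proof}

Let $\theta(\xi)=(\xi;p)(p/\xi;p)$ and, with $y=y_\bn$,
\[
\vartheta_\bn(p)=\prod_{\phi\in X_\bn}\prod_{c=1}^N\frac{\theta(tz_c/\phi)}{\theta(ty_c/\phi)},\qquad
\vartheta_\bn(0)=\prod_{c,d}\frac{(z_c/s_d;q)_{n_d}}{(q^{-n_c}s_c/s_d;q)_{n_d}} .
\]
We now compare an integral with its residue series, as in~\cite{AHKS}.

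\begin{Proposition}\label{prop:Rn}
Let $\lambda=\det z/\det s$. As power series in $p$ and the $B_l$, with coefficients in $\mathbb Q(q,z,s)$,
\begin{multline}\label{eq:Rn}
\sum_{\ell(\mu)\le n}e_\mu(t^n)\,\sP_\mu\Bigl[\frac{Z-S}{1-q}\Bigr]\sQ_\mu\{B+pqZ^*\}\\
=\sum_{|\bn|=n}\vartheta_\bn(p)\sum_{\ell(\mu)\le n}e_\mu(\lambda)\,\sP_\mu(X_\bn)\,\sQ_\mu\{B+pqY_\bn^*\}.
\end{multline}
\end{Proposition}

\begin{proof}
We may assume that $|t|<1$ and that $z$ is small, and we fix a monomial in the $B_l$. Put $f_Z(X)=\Exp[-(B+pqZ^*)X/(1-p)]$. By Lemma~\ref{lem:T}(1), the left side is $T[f_Z;Z]$. Let $X\in\mathcal X_\bn$ and $y=y_\bn$. The quasi-periodicity of $\theta$ gives
\[
\frac{W(X;Z)f_Z(X)}{W(X;Y)f_Y(X)}=\prod_{\phi\in X}\prod_c\frac{\theta(tz_c/\phi)}{\theta(ty_c/\phi)}=\vartheta_\bn(p)(\lambda q^n)^{|X|}.
\]
Now apply Lemma~\ref{lem:T}(2), and then (3) with $\chi=\lambda q^n$. The bound in (3) makes the series uniformly convergent near $p=0$, so we may expand in $p$.
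\end{proof}

At $p=0$ and $B=0$, \eqref{eq:Rn} is Milne's summation
\begin{equation}\label{eq:milne}
\sum_{|\bn|=n}\vartheta_\bn(0)=\frac{(\lambda;q)_n}{(q^{-n};q)_n}.
\end{equation}

\subsection{Connection problem}

\begin{Definition}
Let $0<q<1$ and $|p|<1$. Let $h$ be holomorphic without zeros in $|\phi|<R$, with $h(0)=1$. Suppose that $|y_c|<\varrho<\min(R,|y_c/pq|)$ for all $c$. The $q$-conformal block is
\[
\G(y;v)=\frac{\Exp[-pqYY^*/M]}{\prod_c\prod_{i,k\ge0}h(y_cp^iq^k)}\sum_{k\ge0}v^kJ_k\Bigl[\frac{h(\phi)}{\prod_c(y_c-\phi)(1-pq\phi/y_c)}\Bigr].
\]
\end{Definition}

By Lemma~\ref{lem:conv} it is holomorphic for $|v|<\varrho^N$. On the torus $\{\det y=u,\ |y_c|=|u|^{1/N}\}$ put
\[
d\varpi_{p,q}(y)=\frac{((p;p)(q;q))^{N-1}}{N!\prod_{c\ne d}\Gamma(y_c/y_d)}\prod_{c<N}\frac{dy_c}{2\pi\ii y_c}.
\]
The following equation is the one conjectured in~\cite{GK}. The idea of expanding in $p$ and specializing on a Zariski dense set is borrowed from Rains~\cite{Rains2}.

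\begin{Theorem}\label{thm:5d}
Let $\det z=v$ and $|pq|\,|u|^{1/N}<|z_c|<|u|^{1/N}<R$. Then
\[
\G(z;u)=\frac1{E(v/u)}\oint_{\det y=u}\Gamma(Z/Y)\,\G(y;v)\,d\varpi_{p,q}(y).
\]
\end{Theorem}

\begin{proof}
Choose generic $s_1,\dots,s_N$ of modulus larger than $|u|^{1/N}$, and put $\sigma=\det s$. Write $h=\Exp[B\phi]\prod_c(1-\phi/s_c)$. Both sides are holomorphic in $p$ and in a scaling parameter of $B$. So it suffices to compare Taylor coefficients in $p$ and the $B_l$, for generic $q$. Directly from the definitions,
\[
\G(y;v)=\Exp[-SB/M]\,\Gamma(Y/S)\,\mathcal J_{v/\sigma}(Y-S,B+pqY^*).
\]

\emph{Step 1: expansion in $p$.} Gustafson's integral~\cite{Gus} states that
\begin{equation}\label{eq:gus}
\oint_{\det y=u}\frac{d\varpi_{0,q}(y)}{\prod_{c,d}(z_c/y_d;q)(y_c/s_d;q)}=\frac{(v/\sigma;q)}{(v/u;q)(u/\sigma;q)\prod_{c,d}(z_c/s_d;q)} .
\end{equation}
Let $\langle\cdot\rangle$ be the average with respect to this integrand, and let $\Xi=(Z-Y)(Y^*-S^*)$. The assertion becomes
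\begin{equation}\label{eq:goal}
(u/\sigma;q)\,\mathcal J_{u/\sigma}(Z-S,B+pqZ^*)=\langle F\rangle,
\end{equation}
where
\[
F=\frac{(pv/u;p)}{(p;p)}\Exp\Bigl[\frac{p(\Xi-q\Xi^*)}M\Bigr](v/\sigma;q)\,\mathcal J_{v/\sigma}(Y-S,B+pqY^*).
\]
By~\eqref{eq:Emu}, each coefficient of $(\lambda;q)E_\mu(\lambda)$ in $p$ is a polynomial in $\lambda$. In the expansion given by Proposition~\ref{prop:mac}, only finitely many $\mu$ contribute to a given Taylor coefficient. Hence each coefficient on the left of~\eqref{eq:goal} lies in $\mathbb Q(q,z,s)[u]$. Each coefficient of $F$ is a symmetric Laurent polynomial in $y$ over $\mathbb Q(q,z,s)[u^{\pm1}]$.

\emph{Step 2: the averages.} On $\det y=u$, the products $f_\bk=\prod_{d<N}\prod_c(y_c/s_d;q)_{k_d}$ form a basis of the symmetric Laurent polynomials over $\mathbb Q(q,s)[u^{\pm1}]$. Indeed, they are polynomials in the first $N-1$ elementary symmetric functions. Their top degree parts do not involve $u$, and at $q=1$ these parts are the monomials in $N-1$ independent linear forms.

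Multiplication by $f_\bk$ replaces $s_d$ by $s_dq^{-k_d}$ in~\eqref{eq:gus}. Hence
\[
\langle f_\bk\rangle=\frac{(u/\sigma;q)_{|\bk|}}{(v/\sigma;q)_{|\bk|}}\prod_{c}\prod_{d<N}(z_c/s_d;q)_{k_d}.
\]
So each coefficient of $\langle F\rangle$ is a Laurent polynomial in $u$. It is enough to prove~\eqref{eq:goal} at $u=\sigma t^n$ for all $n\ge0$.

The product $\vartheta_\bn(0)f_\bk(y_\bn)$ vanishes unless $n_d\ge k_d$ for all $d$. Otherwise it equals $\prod_{c,d}(z_c/s_d;q)_{k_d}$ times $\vartheta_{\bn-\bk}(0)$ taken at $s_dq^{-k_d}$. Applying~\eqref{eq:milne}, we find that at $u=\sigma t^n$
\begin{equation}\label{eq:disc}
\langle f\rangle=\frac{(q^{-n};q)_n}{(v/\sigma;q)_n}\sum_{|\bn|=n}\vartheta_\bn(0)f(y_\bn)
\end{equation}
for $f=f_\bk$, and hence for all $f$.

\emph{Step 3: specialization.} Put $u=\sigma t^n$ and $\lambda=v/\sigma$. At $y=y_\bn$ we have
\[
\Exp[p(\Xi-q\Xi^*)/M]=\vartheta_\bn(p)/\vartheta_\bn(0),\qquad (pv/u;p)(\lambda;q)E(\lambda q^n)=(\lambda;q)_n.
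\]
By~\eqref{eq:disc} and Proposition~\ref{prop:mac}, $\langle F\rangle$ is $(q^{-n};q)_n/(p;p)$ times the right side of~\eqref{eq:Rn}. On the other hand, the value of $(\xi;q)E_\mu(\xi)$ at $\xi=t^n$ is zero if $\ell(\mu)>n$, and is $(q^{-n};q)_ne_\mu(t^n)/(p;p)$ otherwise. So~\eqref{eq:goal} reduces to~\eqref{eq:Rn}.
\end{proof}

From now on $h=\prod_{j=1}^{2N}(1-w_j\phi)$, and we write $\G(y;v;w)$. Let $g_0$ satisfy $g_0^N=(pq)^N/\det w$. The substitution $\phi\to g_0/(pq\phi)$ in each $J_k$ gives
\begin{equation}\label{eq:inv}
\G(z;1;w)=\prod_{j,c}\Gamma(w_jz_c)\cdot\G(z^\vee;1;w^\vee),\qquad z_c^\vee=\frac{g_0}{z_c},\quad w_j^\vee=\frac{pq}{g_0w_j}.
\end{equation}
Thus Theorem~\ref{thm:5d} gives two integral representations of $\G(z;1;w)$. One involves the block at $v=\det z$, and the other the block at $g_0^N/v$.

\section{The limit $q\to1$}\label{S4}

\subsection{Positivity}

Let $0<p,q<1$. Put
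\[
\Omega_\lambda(A,B)=\frac{K_\lambda(A,B)}{E(\lambda)}=\sum_k\lambda^k\Omega_k(A,B),\qquad \|A\|^2=\sum_{l\ge1}\frac{|A_l|^2}{lM_l}.
\]
We consider alphabets whose power sums decay exponentially, and we integrate over $|\phi|=1$. Real linear combinations of alphabets are formed on power sums.

\begin{Proposition}\label{prop:pos}
For $|\lambda|<1$,
\[
|\Omega_\lambda(A,B)|^2\le\Omega_{|\lambda|}(A,\bar A)\,\Omega_{|\lambda|}(B,\bar B),\qquad \Omega_{|\lambda|}(A,\bar A)\le e^{\|A\|^2}.
\]
\end{Proposition}

\begin{proof}
By continuity we may take $p$ and $q$ generic. Let $\zeta(\xi)=\Exp[-M\xi]$. The shuffle algebra is spanned by the symmetric rational functions
\[
\mathsf e_{n_1}*\dots*\mathsf e_{n_k}=\sum_{\pi\in\mathfrak S_k}\pi\Bigl(\phi_1^{n_1}\cdots\phi_k^{n_k}\prod_{i<j}\zeta(\phi_i/\phi_j)^{-1}\Bigr),\qquad n_i\in\mathbb Z .
\]
We use the following results of~\cite{Negut}, which builds on~\cite{BS}. The shuffle elements there are ours multiplied by $\prod_{i\ne j}\zeta(\phi_i/\phi_j)$.
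\begin{itemize}
\item[(i)] The shuffle algebra contains all symmetric Laurent polynomials.
\item[(ii)] It carries a symmetric bilinear form given by
\[
(\mathsf e_{n_1}*\dots*\mathsf e_{n_k},F)=\Bigl(\frac{1-pq}M\Bigr)^k\,\mathop{\rm CT}_{|\phi_1|\ll\dots\ll|\phi_k|}\Bigl[\phi_1^{-n_1}\cdots\phi_k^{-n_k}F\prod_{i<j}\zeta(\phi_i/\phi_j)\Bigr].
\]
\item[(iii)] There are elements $P_{k,d}$, in $k$ variables and of degree $d$, whose products with weakly increasing slopes $d/k$ form an orthogonal basis. Elements of equal slope commute. The square norm of such a product is the product of the square norms of its parts of fixed slope, and it is positive for $0<p,q<1$.
\end{itemize}

If $F$ is a Laurent polynomial, the constant term in (ii) is an integral over the unit torus. After symmetrizing, we get $(G,F)=I_k^M[G(\phi^{-1})F(\phi)]$. Let $v_A=\prod_i\Exp[A\phi_i]$. Taking one degree at a time, (i) and (iii) give
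\[
K_\lambda(A,B)=\sum_P\lambda^{k(P)}\frac{(P,v_A)(P,v_B)}{(P,P)},
\]
where $P$ runs over the basis and $k(P)$ is its number of variables.

Let $G$ be homogeneous of degree $d\le0$. In the formula for $(G*F,v_A)$, both $v_A$ and the factors $\zeta$ joining the two groups are power series in the variables of $G$. Hence $(G*F,v_A)$ vanishes for $d<0$, and equals $(G,1)(F,v_A)$ for $d=0$. So negative slopes do not contribute, and slope zero contributes the factor $K_\lambda(0,0)=E(\lambda)$. Therefore $\Omega_\lambda(A,B)$ is the same sum restricted to products of positive slopes.

It follows that each homogeneous part of each $\Omega_k$ is a positive semidefinite kernel. This gives the first inequality. By~\eqref{eq:Emu}, $E_\mu(\lambda)/E(\lambda)$ is regular for $|\lambda|\le1$, and it vanishes at $\lambda=1$ unless $\mu=\varnothing$. So Proposition~\ref{prop:mac} gives $\sum_k\Omega_k(A,B)=\Exp[AB/M]$ in each degree. This gives the second inequality.
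\end{proof}

\subsection{Estimates for the blocks}

For $0<\beta\le1$ we set
\[
p=e^{-\beta b},\quad q=e^{-\beta/b},\quad r=\sqrt{pq},\quad y_c=e^{-\beta a_c},\quad w_j=re^{-\beta m_j}.
\]
We let $a$ vary in the tube $\sum a_c=0$, $|\Re a_c|\le\eta_0:=\min(b,b^{-1})/4$, with $|a|=O(1/\beta)$. Constants $C$ and $c$ are positive and independent of $a$, $\beta$ and of the parameter $\delta$ below. We write
\[
\G(y;v;w)=E(v)\,\cP_\beta(a)\,\cZ_\beta(a;v),\qquad \cP_\beta=\Exp\Bigl[\frac{\sum_jw_jY-pqYY^*}M\Bigr].
\]
By Lemma~\ref{lem:young}, $\cZ_\beta$ is the 5d Nekrasov sum. Let $\varphi_c\in[0,2\pi]$ be the argument of $y_c$, and put $U(y)=\frac12\sum_c\varphi_c(2\pi-\varphi_c)$.

\begin{Proposition}\label{prop:est}
There are constants $n_\beta$, the same for $m$ and $m^\vee$, such that $\Psi_\beta=\cP_\beta\cZ_\beta/n_\beta$ has the following properties. Let $|v|=e^{-\delta}$ with $0<\delta\le1$.
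\begin{itemize}
\item[$(1)$] $\log|\Psi_\beta(a;v)|\le\delta|a|^2/4+C|a|+C\delta^{-3}$.
\item[$(2)$] For every $\epsilon>0$,
\[
\log|\Psi_\beta(a;v)|\le-\frac\delta{\beta^2}\bigl(U(y)-\epsilon\bigr)+C_\epsilon\Bigl(\frac{\delta^2}{\beta^2}+\beta^{-3/2}+\delta^{-1}\Bigr).
\]
\item[$(3)$] As $\beta\to0$, $\Psi_\beta(a;v)\to\cP(a,m)\cZ(a,m;v)$ locally uniformly for $a$ in the tube and $|v|<1$.
\end{itemize}
In particular, $\F(\cdot,m;x)$ is admissible for $|x|<1$. Its norm is at most $\exp(C\delta^{-3})$ when $|x|=e^{-\delta}$ and $\delta\le1$.
\end{Proposition}

\begin{proof}
\emph{Step 1: termwise limits.} For $\Re\xi>0$, the third derivative of $\log\Exp[e^{-\beta\xi}/M]$ is a Riemann sum for that of $\log\Gamma_b(\xi)$. So these two functions differ by $o(1)$ plus a quadratic polynomial in $\xi$. In $\cP_\beta$ the dependence of these polynomials on $a$ cancels, and what remains depends on $m$ only through $\sum m_j$ and $\sum m_j^2$. This defines $n_\beta$, with $\cP_\beta/n_\beta\to\cP$.

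The coefficient of $v^k$ in $\cZ_\beta$ is a finite sum of ratios of factors $(1-e^{-\beta\ell})/\beta$, where $\ell$ is linear in $a$, $m$, $b^{\pm1}$. Near $\beta=0$ it is therefore a holomorphic function divided by a product of such forms $\ell$. For $\beta>0$ the contour integrals show that it is regular for $a$ in the tube and $b$ near the positive axis. So the forms $\ell$ which vanish there divide the numerator, and the coefficient is regular at $\beta=0$ as well. Its value at $\beta=0$ is the coefficient of $\cZ$. Hence (3) follows from (1).

\emph{Step 2: reduction to a positive measure.} Rescaling $\phi$ gives $E(v)\cZ_\beta=K_\lambda(rY-S',rY^*-S'')$, where
\[
\lambda=vw_1\cdots w_N,\qquad S'=\sum_{j\le N}e^{\beta m_j},\qquad S''=\sum_{j>N}e^{-\beta m_j}.
\]
For $|\xi|\le e^{-\delta}$ we have $\xi\partial_\xi\log E(\xi)=O(1/(\beta\delta))$. So multiplying the argument of $E$ by $e^{O(\beta)}$ costs a factor at most $e^{C/\delta}$. The measure in $J_k$ is positive, $|\lambda|=r^Ne^{-\delta}$, and $r|1-\xi|^2\le|1-r\xi|^2$ for $|\xi|=1$. Put $\Lambda(A)=\log\Omega_{e^{-\delta}}(A,\bar A)$. Proposition~\ref{prop:pos} now yields
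\begin{equation}\label{eq:red}
\log|\cZ_\beta|\le\tfrac12\Lambda(A)+\tfrac12\Lambda(B)+C/\delta,\qquad A=r(Y-S'),\quad B=r(Y^*-S'').
\end{equation}
The function $\Lambda$ is the logarithm of a Laplace transform, hence convex, and $\Lambda\le\|\cdot\|^2$.

\emph{Step 3: the factor $\cP_\beta$.} Split $A=A^0+A^1$ with $A^0=r(Y-N)$, and put $B^0=r(Y^*-N)$. Then
\begin{multline*}
\log\Bigl|\frac{\cP_\beta(a)}{\cP_\beta(0)}\Bigr|+\frac{\|A^0\|^2+\|B^0\|^2}2\\
=\sum_{l\ge1}\frac{\frac12|A^0_l-\bar B^0_l|^2+\Re\bigl((\sum_jw_j^l-2Nr^{2l})(Y_l-N)\bigr)+Nr^{2l}\Re(Y_l-Y_l^*)}{lM_l}.
\end{multline*}
Let $\tau=\beta l$ and $\psi=\min(1,\tau(1+|a|))$. Since $\sum a_c=0$, each of the three terms in the numerator is $O(\tau\psi^2e^{-c\tau})$, and $A^0_l,B^0_l=O(\psi^2e^{-c\tau})$. Also $M_l\ge c\min(1,\tau)^2$. Summing over $l$, we get
\begin{equation}\label{eq:pert}
\log|\cP_\beta/n_\beta|\le-\tfrac12\|A^0\|^2-\tfrac12\|B^0\|^2+C(1+|a|),\qquad \|A^0\|,\|B^0\|\le C(1+|a|).
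\end{equation}

\emph{Step 4: proof of $(1)$.} The norm of $A^1$ is not bounded as $\beta\to0$, so we compare it with a block of rank one. For $N=1$ and $y=1$, the Cauchy identity and the specialization~\cite[VI (6.17)]{Mac} give the well-known formula $\cZ_\beta=\Exp[-v(1-w_1)(1-w_2)/M]$. For $H=r(1-s)$ with $|s|=1$, this reads $\Omega_\lambda(H,\bar H)=\Exp[\lambda H\bar H/M]$.

Let $0<\eta\le1/4$ and take $s=\exp(\beta\sum_{j\le N}m_j/\eta)$. Then $\Lambda(H)\le C/(\eta^2\delta)$. The terms linear in $\tau$ cancel in $A^1_l-\eta H_l$, so this difference is $O(\tau^2r^l/\eta)$, and $\|A^1-\eta H\|\le C/\eta$. By convexity,
\[
\Lambda(A)\le\eta\Lambda(H)+\frac{\|A-\eta H\|^2}{1-\eta}\le(1+3\eta)\|A^0\|^2+\frac C{\eta^3}+\frac C{\eta\delta}.
\]
The same holds for $B$. Take $\eta=c\delta$ with $c$ small, and use~\eqref{eq:red} and~\eqref{eq:pert}.

\emph{Step 5: proof of $(2)$.} Let $0<\sigma<1$. The function $\sum_{l\in\mathbb Z}\sigma^{|l|+1}\phi^l$ is positive on the unit circle and has mean $\sigma$. Multiply the weight in $K_{e^{-\delta}}(A,\bar A)$ by the exponential of $\delta$ times this function. With $D_l=\delta l\sigma^{l+1}$, and since $E(e^{-\delta})\ge1$, we obtain
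\[
e^{\Lambda(A)}\le K_{e^{-\delta(1-\sigma)}}(A+D,\bar A+D)\le E(e^{-\delta(1-\sigma)})\,e^{\|A+D\|^2}.
\]
Here $\log E(e^{-\delta(1-\sigma)})\le C_\sigma(\beta^{-1}+\delta^{-1})$, $\|D\|^2\le C_\sigma\delta^2/\beta^2$ and $\|A^1\|^2\le C\log(2/\beta)$. So the terms of $\|A+D\|^2$ containing $A^1$ are $O_\sigma(\beta^{-3/2})$. The cross term of $A^0$ and $D$ is
\[
2\delta\sum_l\frac{\sigma^{l+1}\Re A^0_l}{M_l}=\frac{2\delta}{\beta^2}\sum_c\sum_l\sigma^{l+1}\frac{\cos l\varphi_c-1}{l^2}+O_\sigma(\beta^{-1}).
\]
As $\sigma\to1$, the double sum tends uniformly to $-U(y)/2$. The same computation applies to $B$. Choose $\sigma$ close to $1$, and use~\eqref{eq:red} and~\eqref{eq:pert}.

The last assertion follows from (1) and (3), because $|(-x)^{-\sum a_c^2/2}|\le e^{-\delta|a|^2/2+C(1+|a|)}$. For smaller $|x|$ use the maximum principle.
\end{proof}

\subsection{Estimates for the kernel}

Put $\xi'=Q/2-\xi$. Narukawa's product formula~\cite{Nar} (see also~\cite{Rains1}) reads
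\[
\Gamma(e^{-\beta\xi})=\exp\Bigl(\frac{\pi^2\xi'}{3\beta}-\frac{\beta\xi'^3}6+\frac{\beta(b^2+b^{-2})\xi'}{24}\Bigr)S_b(\xi)\prod_{n\ge1}\Phi_+\Bigl(\xi+\frac{2\pi\ii n}\beta\Bigr)\Phi_-\Bigl(\xi-\frac{2\pi\ii n}\beta\Bigr).
\]
Define
\[
\tilde\Gamma(\xi)=e^{-\pi^2\xi'/(3\beta)}\Gamma(e^{-\beta\xi}),\qquad \Pi(X)=\frac{X^3+\pi^2X}{6\beta^2}-\frac{(b^2+b^{-2})X}{24}.
\]
The product formula and~\eqref{eq:Phi} have the following consequences as $\beta\to0$.
\begin{itemize}
\item[(a)] $\tilde\Gamma\to S_b$ locally uniformly. For $|\Re\xi|\le2\eta_0$, the function $\tilde\Gamma(\xi)(1-e^{-\beta\xi})/\beta$ and its reciprocal are $O(e^{C|\xi|})$.
\item[(b)] $\Gamma(-re^{-X})=e^{\Pi(X)}(1+o(1))$, uniformly on compact subsets of $|\Im X|<\pi$.
\item[(c)] If $|\Im X|\le\pi$ and $0<\eta\le\Re X/\beta+Q/2\le C/\beta$ with $\eta\le1$, then $|\Gamma(-re^{-X})|\le\eta^{-1}e^{\Re\Pi(X)+C/\beta}$.
\end{itemize}
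For (c) one also uses $\Phi_\pm(\xi+b)=(1-e^{\pm2\pi\ii b\xi})\Phi_\pm(\xi)$.

Let $\gamma$ range over a compact set of points of $(\ii\R)^{N-1}$ with distinct coordinates, and let $\Im L$ range over a compact subset of $(-\pi,\pi)$. Put
\[
v=-e^{-L},\qquad z_i=e^{-\beta\gamma_i}\ \ (i<N),\qquad z_N=\frac v{z_1\cdots z_{N-1}},\qquad X=L-\beta\sum_i\gamma_i-\frac{\beta Q}2 .
\]
Then $z_N/y_c=-re^{-(X-\beta a_c)}$. We normalize the block by
\[
\mathcal N_\beta(\gamma,L)=n'_\beta\exp\Bigl(N\Pi(X)-\frac{\pi^2N}{3\beta}\sum_i\gamma_i\Bigr),\qquad
n'_\beta=n_\beta\Bigl(\frac{\beta(p;p)(q;q)}{2\pi}\Bigr)^{N-1}.
\]

\begin{Proposition}\label{prop:lim}
There is $\delta_0>0$ such that, for small $\beta$, the function $G_\beta(\gamma,L)=\G(z;1;w)/\mathcal N_\beta(\gamma,L)$ continues holomorphically to $0<\delta=\Re L<\delta_0$. There it satisfies $|G_\beta|\le\exp(C\delta^{-3})$, and
\[
\lim_{\beta\to0}G_\beta(\gamma,L)=\U\bigl[(-v)^{-\sum a_c^2/2}\,\cP(a,m)\cZ(a,m;v)\bigr](\gamma)
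\]
locally uniformly.
\end{Proposition}

\begin{proof}
Apply Theorem~\ref{thm:5d} with $u=1$, insert $N!\,\rho(z,y)$ from~\eqref{eq:rho}, and move the contour to~\eqref{eq:contour} with $\eta=\delta/N$. The resulting integral is valid for $|z_i|=1$ ($i<N$) and $|z_N|=e^{-\delta}$. It gives the continuation.

After division by $\mathcal N_\beta$, the integrand is the product of three factors. The first is $\Psi_\beta$. The second is
\[
\mathcal A=e^{-N\Pi(X)}\prod_c\Gamma(z_N/y_c).
\]
The third consists of $\rho$, the functions $\tilde\Gamma(\gamma_i-a_c)$, and the functions $\tilde\Gamma(a_c-a_d)^{-1}$. By (a), the third factor is $O(\delta^{-N}e^{C|a|})$, and it converges to the corresponding factor in the continuation of~\eqref{eq:U}. Here we use that $z_N$ stays away from $1$.

Fix a small $\varepsilon>0$. First consider the region $|a|\le\varepsilon/\beta$. There (b) applies, and
\[
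\sum_c\Pi(X-\beta a_c)-N\Pi(X)=\frac X2\sum_ca_c^2-\frac\beta6\sum_ca_c^3 .
\]
Hence $\mathcal A\to(-v)^{-\sum a_c^2/2}$ and $\log|\mathcal A|\le-\delta|a|^2/2+C(1+|a|)$. By Proposition~\ref{prop:est}(1), the integrand is at most $\exp(-\delta|a|^2/4+C|a|+C\delta^{-3})$. So this region contributes at most $\exp(C\delta^{-3})$. By dominated convergence, its contribution has the stated limit.

On the rest of the torus, $y$ is bounded away from $(1,\dots,1)$. Let $\varphi\in(0,2\pi)$ be the argument of $v$. By (c),
\[
\log|\mathcal A|\le-\frac\delta{2\beta^2}\sum_c\bigl((\pi-|\varphi-\varphi_c|)^2-(\pi-\varphi)^2\bigr)+\frac C\beta+\frac C\delta .
\]
We combine this with Proposition~\ref{prop:est}(2), using the identity
\[
\frac12\sum_c\bigl((\pi-|\varphi-\varphi_c|)^2-(\pi-\varphi)^2\bigr)+U(y)=\sum_c\min(\varphi,\varphi_c)\bigl(2\pi-\max(\varphi,\varphi_c)\bigr).
\]
The right side is at least $3c_1$ on this region, for some $c_1>0$. Take $\epsilon=c_1$, and then $\delta_0\le\eta_0$ with $C_\epsilon\delta_0\le c_1$. The contribution of this region is then at most
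\[
\exp\bigl(-c_1\delta\beta^{-2}+C\beta^{-3/2}+C\delta^{-1}\bigr).
\]
This is at most $\exp(C\delta^{-3})$ for all $\beta$, and it tends to zero for fixed $\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We use the log-log theorem of Levinson and Sj\"oberg in the following form~\cite[Chapter VII.D]{Koo}. A family of holomorphic functions on a rectangle which satisfy $|f(L)|\le\exp(C|\Re L|^{-3})$ is locally uniformly bounded, including on the line $\Re L=0$.

For fixed $\beta$, the series defining $\G(z;1;w)$ converges in a neighbourhood of $\Re L=0$. Proposition~\ref{prop:lim} continues it to $0<\Re L<\delta_0$.

For $\Re L<0$ we use~\eqref{eq:inv} with $g_0=e^{2\beta m_0}$. Then $w^\vee$ corresponds to $m^\vee$, and $z^\vee$ corresponds to $\gamma^\vee$ and $L^\vee=-L-2N\beta m_0$. So, with $G^\vee_\beta$ the function attached to $m^\vee$,
\[
G_\beta(\gamma,L)=\mathcal R_\beta\,G^\vee_\beta(\gamma^\vee,L^\vee),\qquad
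\mathcal R_\beta=\frac{\mathcal N_\beta(\gamma^\vee,L^\vee)}{\mathcal N_\beta(\gamma,L)}\prod_{j,c}\Gamma(w_jz_c).
\]
We compute the limit of $\mathcal R_\beta$. The constants $n'_\beta$ cancel. So do the terms in $\pi^2/(3\beta)$, since
\[
N\sum_i\gamma_i-N\sum_i\gamma_i^\vee-\sum_{j,i}(m_j+\gamma_i)=0.
\]
Put $L'=L-\beta\sum\gamma_i$. The function $\Pi$ is odd. By (b), the remaining exponent is
\[
\sum_j\Pi(L'+\beta m_j)-N\Pi\bigl(L'+2\beta m_0+\tfrac{\beta Q}2\bigr)-N\Pi\bigl(L'-\tfrac{\beta Q}2\bigr)+o(1).
\]
In its Taylor expansion about $L'$, the terms of order $0$ and $1$ cancel. The term of order $2$ tends to
\[
\frac L2\Bigl(\sum_jm_j^2-N\bigl(2m_0+\tfrac Q2\bigr)^2-\frac{NQ^2}4\Bigr)=-L(\Delta_m+NQm_0),
\]
and the term of order $3$ is $O(\beta)$. With $x=-e^{-L}$ we obtain
\[
\mathcal R_\beta\to(-x)^{\Delta_m+NQm_0}\prod_{i,j}S_b(Q/2+m_j+\gamma_i).
\]

Thus $G_\beta$ is holomorphic for $|\Re L|<\delta_0$ and is bounded by $\exp(C|\Re L|^{-3})$. It converges on both sides of the line $\Re L=0$. By the log-log theorem and Vitali's theorem it converges on the whole rectangle, locally uniformly in $\gamma$. Multiply the limit by $(-x)^{-\Delta_m/2}(1-x)^{-NQm_0}$. We get a function $H(\gamma;x)$ which is holomorphic in $x$ across the unit circle, away from $x=1$, and which satisfies
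\[
H(\cdot;x)=\U\F(\cdot,m;x)\quad(|x|<1),\qquad H(\cdot;x)=\D\U\F(\cdot,m^\vee;1/x)\quad(|x|>1).
\]

Let $\chi\in\mathcal H'$ be continuous, with compact support in the set of points with distinct coordinates. Then $\langle H(\cdot;x),\chi\rangle$ is holomorphic on $\C\setminus[0,\infty)$. Near the unit circle it is bounded by $\|\chi\|\exp(C|\Re L|^{-3})$, by Propositions~\ref{prop:iso} and~\ref{prop:est}. By the log-log theorem it is locally bounded by $C\|\chi\|$. Since such $\chi$ are dense, $H$ is a holomorphic function with values in $\mathcal H'$.

For $|x|<1$ we have $(1-\U\U^*)H=0$, so this holds for all $x$. Hence $\U^*H$ is the required continuation of $\F(\cdot,m;x)$, and its image under $\U$ is $H$. This proves the braiding relation for $|x|>1$. The same argument continues $\F(\cdot,m^\vee;x)$, so the relation holds on the whole cut plane. \qed

\begin{Remark}
We have treated real $b$, imaginary masses, primary external fields and the move $x\to1/x$. The fusion move $x\to1-x$ is not covered; for $N\ge3$ it leads to blocks that are not Nekrasov functions of this type. The central charge $c=N-1$ and the case $q=t$ of~\cite{Nagoya} correspond to $pq=1$. They lie outside the range of Proposition~\ref{prop:pos}.
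\end{Remark}

\end{document}
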